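\documentclass{amsart}
\usepackage{amssymb,mathtools}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\real}{Re}
\DeclareMathOperator{\imag}{Im}
\newcommand{\eps}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\tU}{\widetilde{U}}
\newcommand{\tL}{\widetilde{L}}
\newcommand{\tK}{\widetilde{K}}
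\newcommand{\sub}{e^{o(1/\eps)}}

\begin{document}

\title[Semiclassical Limit for Focusing NLS]{The Semiclassical Limit of the Focusing Nonlinear Schr\"odinger Equation with Non-Analytic Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the semiclassical focusing nonlinear Schr\"odinger equation on the circle for WKB data that are not analytic. The modulation equations are elliptic and in general have no solution for such data. We prove that the mass and momentum densities nevertheless have weak limits, for all times, for almost every amplitude with respect to a Gaussian measure on a Sobolev, Gevrey or quasi-analytic class. The limits are given by a well-posed problem of potential theory. If the initial phase is constant, the limiting density does not move at all. The same limit is selected for analytic data by a random perturbation that is not exponentially small. The limiting problem and the recovery of the mass have analogues in the partial transmission coefficient and the Plancherel formula from the work of Jenkins, Liu, Perry and Sulem \cite{JLPS18} on soliton resolution, though here the number of solitons diverges. The new ingredient is an identity for the monodromy matrix which, after a Gaussian integration by parts, excludes exponentially accurate cancellations at all later times.
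\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper, we find the weak limits as $\eps\to0$ of the mass and momentum densities for the focusing nonlinear Schr\"odinger equation (NLS)
\begin{subequations}\label{cauchy}
\begin{align}
\label{NLS} i\eps q_t+\tfrac12\eps^2q_{xx}+|q|^2q&=0,\\
\label{data} q(x,0)&=A(x)e^{iS(x)/\eps}
\end{align}
\end{subequations}
on $\T=\R/2\pi\Z$. We do so for all times, for every phase $S:\T\to\R$ with $S'\in\calB$, and for almost every amplitude $A\in\calB$. Here $\calB$ is the Hilbert space with norm
\[
\|f\|_\calB^2=\sum_{k\in\Z}w(k)^2|\hat f(k)|^2,\qquad w(k)=\langle k\rangle^pe^{\omega(|k|)},
\]
where $p\ge3$ and $\omega\ge0$ is nondecreasing, subadditive, and satisfies
\begin{equation}\label{subexp}
\omega(k)=o(k)\quad\text{as }k\to\infty .
\end{equation}
The space $\calB$ is an algebra. The choices $\omega=0$, $\omega=k^\alpha$ with $0<\alpha<1$, and $\omega=k/\log(e+k)$ give Sobolev, Gevrey and quasi-analytic classes.

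Formally, the densities $\rho^\eps=|q|^2$ and $j^\eps=\eps\imag(\bar qq_x)$ tend to a solution of
\begin{equation}\label{euler}
\rho_t+j_x=0,\qquad j_t+\Big(\frac{j^2}{\rho}-\frac{\rho^2}{2}\Big)_x=0 .
\end{equation}
For KdV and for defocusing NLS the corresponding system is hyperbolic. There the limit was continued past the breaking time, for suitable classes of data, by Lax and Levermore \cite{LL83} and by Jin, Levermore and McLaughlin \cite{JLM99}. The system \eqref{euler} is elliptic, and its Cauchy problem is in general unsolvable for non-analytic data (see \cite{Me05}). Whether \eqref{cauchy} has a limit for such data, and what the limit is, is a long-standing question. It was studied numerically by Clarke and Miller \cite{CM02}.

The known results rely on analyticity or on explicit spectral data. G\'erard \cite{Ge93} justified \eqref{euler} for analytic data and short times. Steepest descent gives strong asymptotics, up to and beyond breaking, for soliton ensembles built from analytic profiles \cite{KMM03}, for special classes of analytic data \cite{TVZ04,BT13}, and for square barriers \cite{JM14}. For non-analytic profiles the direct spectral problem is treated in \cite{HK21,BOT22}. We know of no earlier result that identifies the limit at a positive time for smooth, nowhere analytic data. In the physics literature, the state produced by modulational instability in the presence of noise has been observed numerically \cite{AZ15} and modeled by a gas of bound solitons with random phases \cite{GAZ19}. Our theorem for constant $S$ agrees with this picture, and it makes no assumption on the spectral data.

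\subsection{The Lax Pair and the Limiting Problem}

Zakharov and Shabat \cite{ZS72} showed that \eqref{NLS} is the compatibility condition of
\begin{equation}\label{lax}
\eps\Psi_x=L\Psi,\qquad \eps\Psi_t=V\Psi,
\end{equation}
where $\sigma_3=\mathrm{diag}(1,-1)$ and
\[
L=-i\lam\sigma_3+Q,\qquad V=\lam L+\tfrac i2\sigma_3(\eps Q_x-Q^2),\qquad
Q=Q_q=\begin{pmatrix}0&q\\-\bar q&0\end{pmatrix}.
\]
We write $\lam=\xi+i\eta\in\C^+$, $u=S'$, and $\theta=x\lam+t\lam^2$. The data enter the limit only through the local growth rate of the initial spectral problem and its integrals,
\begin{equation}\label{gamma}
\begin{gathered}
\gamma(x;\lam)=\Big|\imag\sqrt{(\lam+u(x)/2)^2+|A(x)|^2}\Big|,\\
G(y;\lam)=\int_0^y\gamma(x;\lam)\,dx,\qquad \Gamma(\lam)=G(2\pi;\lam).
\end{gathered}
\end{equation}
Functions of $\lam$ that agree almost everywhere are identified.

\begin{problem}\label{prob}
Given $x,t\in\R$, find a function $g:\C^+\to\R$ such that:
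\begin{itemize}
\item[(i)] for every $y\in\R$, the function $|g-G(y;\cdot)|$ is subharmonic in $\C^+$;
\item[(ii)] $|g(\lam)-\imag\theta|\le C\eta/(1+|\lam|)$ for some constant $C$.
\end{itemize}
\end{problem}

This problem resembles a step in the method of \cite{JLPS18}, which builds on \cite{BJM18}. There, the sign of the imaginary part of the phase decides which part of the spectrum lies on a given side of the point $(x,t)$. That part is collected in a partial transmission coefficient, and the mass on that side is read off through a weak Plancherel formula. In \eqref{cauchy} there are about $1/\eps$ solitons. The partial transmission coefficient is then exponential in $1/\eps$ and takes part in the decision. One should think of $e^{g/\eps}$ as the modulus of its product with $e^{-i\theta/\eps}$. Condition (i) says that $\Delta g\ge\Delta G(y)$ where $g>G(y)$: at such $\lam$, the solitons that started to the left of $y$ are to the left of $x$ at time $t$.

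This interpretation is not used in the proofs. It makes Problem~\ref{prob} a relative of the soliton gas equation of El and Kamchatnov \cite{EK05}, and in particular of the fixed-point problem for height fields of H\"ubner and Doyon \cite{HD24}. For the Toda lattice, whose Lax operator is self-adjoint, an equation of this kind was recently derived at small density by Aggarwal and Nicoletti \cite{AN26}.

Unlike \eqref{euler}, Problem~\ref{prob} defines a well-posed evolution.

\begin{theorem}\label{thm:problem}
Let $A:\T\to\C$ and $u:\T\to\R$ be continuous, with $\int_\T u=0$. For all $x,t\in\R$, Problem~\ref{prob} has a solution. There is a number $m(x,t)$ such that every solution satisfies
\begin{equation}\label{expansion}
g(\lam)=\imag\Big(x\lam+t\lam^2+\frac{m(x,t)}{2\lam}\Big)+O(|\lam|^{-2}),\qquad \lam\to\infty .
\end{equation}
Moreover:
\begin{itemize}
\item[(i)] If $u\not\equiv0$, the solution is unique. If $u\equiv0$, then $m(x,t)=\int_0^x|A|^2$.
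\item[(ii)] $m(x,t)$ depends continuously on $(|A|,u)$ in the uniform norm.
\item[(iii)] $m$ is Lipschitz in $x$, and $0\le m_x\le4r_0^2$, where $r_0=1+\|A\|_\infty+\|u\|_\infty$.
\end{itemize}
\end{theorem}

\subsection{The Semiclassical Limit}

Let $\alpha_k,\beta_k$, $k\in\Z$, be independent standard real Gaussian variables, and set
\begin{equation}\label{W}
W(x)=\sum_{k\in\Z}\frac{\alpha_k+i\beta_k}{\langle k\rangle w(k)}\,e^{ikx}.
\end{equation}
The law of $W$ is a measure on $\calB$ with full support. Fix $A_0\in\calB$ and numbers $s_\eps\in(0,1]$ such that
\begin{equation}\label{seps}
s_\eps\to s_0\in[0,1],\qquad \eps\log s_\eps\to0\qquad\text{as }\eps\to0,
\end{equation}
and put
\[
A^\eps=A_0+s_\eps W,\qquad A=A_0+s_0W .
\]
If $s_\eps\equiv1$, the amplitude is a single random function that does not depend on $\eps$. If $s_0=0$, it is a vanishing perturbation of an arbitrary $A_0\in\calB$. Our main result covers both cases.

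\begin{theorem}\label{thm:main}
Let $S:\T\to\R$ satisfy $u=S'\in\calB$, and let $q^\eps$ solve \eqref{NLS} with $q^\eps(\cdot,0)=A^\eps e^{iS/\eps}$. Let $m$ be given by Theorem~\ref{thm:problem} for the pair $(A,u)$, and put $\rho=m_x$. Then, for every $T>0$,
\begin{equation}\label{limit}
\sup_{|t|\le T}\ \sup_{0\le x\le2\pi}\Big|\int_0^x\big(|q^\eps(y,t)|^2-\rho(y,t)\big)\,dy\Big|\longrightarrow0 .
\end{equation}
The convergence holds in probability as $\eps\to0$. It holds almost surely along any sequence $\eps_n\to0$ with $\eps_n\log n\to0$, such as $\eps_n=1/n$. In the same two senses, $j^\eps$ converges in distributions on $\T\times\R$ to the unique $j$ with $j_x=-\rho_t$ and $\int_\T j\,dx=\int_\T|A|^2u\,dx$.
\end{theorem}

Combining the two theorems gives an explicit answer for data without a phase.

\begin{corollary}\label{cor:frozen}
If $S$ is constant then, in the sense of Theorem~\ref{thm:main},
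\[
|q^\eps(\cdot,t)|^2\rightharpoonup|A|^2\quad\text{for all }t\in\R,\qquad j^\eps\rightharpoonup0 .
\]
Unless $|A|$ is constant, the limit solves \eqref{euler} on no time interval.
\end{corollary}

\begin{remark}
Condition \eqref{subexp} cannot be relaxed to $\omega(k)=ck$. In that case $A$ is analytic, and for $s_\eps\equiv1$ and $S=0$ the limit solves \eqref{euler} for a short time \cite{Ge93}. It then has $\rho_{tt}=-\frac12(|A|^4)_{xx}$ at $t=0$, so it is not stationary. Corollary~\ref{cor:frozen} shows that this self-focusing is destroyed by a smooth random perturbation of size $\eps^{100}$, or even $e^{-1/\sqrt\eps}$.
\end{remark}

\begin{remark}
Theorem~\ref{thm:main} concerns weak limits on the circle, outside a null set of data. It does not decide what happens for an individually prescribed amplitude with no perturbation.
\end{remark}

The paper is organized as follows. In Section~\ref{sec:monodromy} we prove an identity for the monodromy matrix $M$ (Proposition~\ref{prop:identity}). It writes the time derivative of the size of $M$ as a derivative along vector fields that commute with NLS. In Section~\ref{sec:random} we move this derivative to $t=0$ and integrate by parts in the Gaussian variables. This shows that $\|M\|$ exceeds its spectral radius by at most a factor $\sub$, at all times. The step is needed because the spectral problem is not self-adjoint. In Section~\ref{sec:problem} we prove uniqueness for Problem~\ref{prob}. Theorems~\ref{thm:problem} and~\ref{thm:main} are proved in Section~\ref{sec:limit}. Appendix~\ref{app:plancherel} contains the Plancherel inequality that recovers the mass, and Appendix~\ref{app:wkb} contains an elementary WKB estimate.

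\section{Transfer matrices and an identity for the monodromy}\label{sec:monodromy}

In this section $\eps$ is fixed and nothing is random. We use the standard facts that \eqref{NLS} is globally well posed in $H^3(\T)$ and conserves $\int\rho^\eps dx$ and $\int j^\eps dx$. The flow map is $C^1$, and it is bounded with bounded derivative on bounded sets of data and times. For matrices, $\|\cdot\|$ is the operator norm, $|Z|^2=\tr ZZ^*$, and $L^2$ norms are taken with $|\cdot|$.

\subsection{Transfer matrices}

For points $P=(x,t)$ and $P'=(x',t')$ of $\R^2$, let $U(P,P';\lam)$ solve \eqref{lax} in $P$, with $U(P',P')=I$. It is entire in $\lam$ and has determinant one, so $\|U^{-1}\|=\|U\|\ge1$. Hence
\[
d(P,P';\lam)=\eps\log\|U(P,P';\lam)\|
\]
is a pseudometric in $(P,P')$ and a subharmonic function of $\lam$. The use of this subharmonicity is familiar from the theory of Lyapunov exponents \cite{CS83}.

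We have $L(\lam)^*=-L(\bar\lam)$ and $V(\lam)^*=-V(\bar\lam)$, and
\begin{equation}\label{herm}
L+L^*=2\eta\sigma_3,\qquad V+V^*=4\xi\eta\sigma_3+2i\eta Q .
\end{equation}
Join $P'$ to $P$ by two horizontal segments and a vertical segment with abscissa $y$. Gronwall's inequality along this path, averaged over $y\in[x,x+\ell]$, gives
\begin{equation}\label{equi}
d(P,P';\lam)\le\eta\Big(|x-x'|+2\ell+\big(2|\xi|+\ell^{-1/2}\|q\|_{L^2}\big)|t-t'|\Big),\qquad 0<\ell\le1 .
\end{equation}
So, for solutions of bounded mass, $d$ is locally bounded and is equicontinuous in $(P,P')$, uniformly in $\eps$.

When both points have the same time we write $U(x,x')$ and $d(x,x')$. The derivative of $U$ with respect to the potential, in a direction $b$, is
\begin{equation}\label{duhamel}
D_bU(x,x')=\frac1\eps\int_{x'}^xU(x,y)\,Q_b(y)\,U(y,x')\,dy .
\end{equation}
The monodromy matrix and its traceless part are
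\[
M(x,t)=U\big((x+2\pi,t),(x,t)\big),\qquad K=M-\tfrac12(\tr M)I .
\]
Both are periodic in $x$. The trace of $M$ does not depend on $(x,t)$, and
\begin{equation}\label{Keq}
\eps K_x=[L,K],\qquad \eps K_t=[V,K].
\end{equation}

\subsection{Squared eigenfunctions}

Fix $\lam\in\C^+$, and regard $K$ as a function of the potential $q\in H^3(\T)$. For $c\in\C$ define a vector field on $H^3(\T)$ by
\[
Y_c(q)=cK_{12}+\overline{cK_{21}} .
\]
The next lemma is the classical fact that squared eigenfunctions solve the linearized equation (see \cite{Ka76}).

\begin{lemma}\label{lem:commute}
The derivative of the flow map $q(0)\mapsto q(t)$ sends $Y_c(q(0))$ to $Y_c(q(t))$.
\end{lemma}

\begin{proof}
The first equation in \eqref{Keq} reads
\begin{gather*}
\eps\partial_xK_{11}=qK_{21}+\bar qK_{12},\\
\eps\partial_xK_{12}=-2i\lam K_{12}-2qK_{11},\qquad
\eps\partial_xK_{21}=2i\lam K_{21}-2\bar qK_{11}.
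\end{gather*}
Differentiating once more and comparing with the second equation, we find
\begin{align*}
\eps\partial_tK_{12}&=\tfrac i2\eps^2\partial_x^2K_{12}+2i|q|^2K_{12}+iq^2K_{21},\\
\eps\partial_tK_{21}&=-\tfrac i2\eps^2\partial_x^2K_{21}-2i|q|^2K_{21}-i\bar q^2K_{12}.
\end{align*}
Thus $Y=Y_c$ satisfies $\eps Y_t=\frac i2\eps^2Y_{xx}+2i|q|^2Y+iq^2\overline Y$, which is the linearization of \eqref{NLS}.
\end{proof}

Let $\calX=D_{Y_1}+iD_{Y_i}$, acting on complex-valued functions of $q$, and let
\[
F(q)=\int_\T\tr(QK)\,dx .
\]

\begin{proposition}\label{prop:identity}
Along every $H^3$ solution of \eqref{NLS},
\begin{equation}\label{identity}
\eps\frac{d}{dt}\int_\T|K|^2\,dx=4i\eta^2\,(\calX F)(q(t)).
\end{equation}
\end{proposition}

\begin{proof}
Put $R=[K,K^*]$. From \eqref{Keq} and \eqref{herm},
\[
\eps\partial_x|K|^2=2\eta\tr(\sigma_3R),\qquad
\eps\partial_t|K|^2=4\xi\eta\tr(\sigma_3R)+2i\eta\tr(QR).
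\]
Integration over $\T$ gives
\begin{equation}\label{id1}
\int_\T\tr(\sigma_3R)\,dx=0,\qquad \eps\frac d{dt}\int_\T|K|^2dx=2i\eta\int_\T\tr(QR)\,dx .
\end{equation}

Next, $Q_{Y_c}=\frac c2[\sigma_3,K]+\frac{\bar c}2[\sigma_3,K^*]$, so that $\calX Q=[\sigma_3,K^*]$. Let $N=-K^*/(2\eta)$. Since $\eps K^*_x=[L(\bar\lam),K^*]$ and $L(\bar\lam)-L(\lam)=-2\eta\sigma_3$, we have
\[
\calX Q=\eps N_x-[L,N].
\]
With this matrix in place of $Q_b$, the integrand in \eqref{duhamel} equals $\eps\partial_y\big(U(x,y)N(y)U(y,x')\big)$. As $N$ is periodic, $\calX M=[N,M]$, and therefore $\calX K=R/(2\eta)$. It follows that
\[
\calX F=\int_\T\tr\big([\sigma_3,K^*]K\big)\,dx+\frac1{2\eta}\int_\T\tr(QR)\,dx .
\]
The first integrand is $-\tr(\sigma_3R)$, so \eqref{id1} gives \eqref{identity}.
\end{proof}

\section{Growth of the monodromy matrix for random data}\label{sec:random}

From now on $\eps$ runs through a fixed sequence $\eps_n\to0$ with $\eps_n\log n\to0$. Every sequence tending to zero has such a subsequence, so convergence in probability will follow from almost sure convergence. Since $\sum_ne^{-\delta/\eps_n}<\infty$ for each $\delta>0$, Markov's inequality and the Borel--Cantelli lemma show that, for random variables $X_\eps\ge0$,
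\begin{equation}\label{BC}
\E X_\eps\le\sub\quad\Longrightarrow\quad X_\eps\le\sub\ \text{ almost surely}.
\end{equation}
Conditions \eqref{subexp} and \eqref{seps} give
\begin{equation}\label{key}
w(N/\eps)/s_\eps=\sub\qquad\text{for every fixed }N .
\end{equation}
This is the only way in which non-analyticity is used.

Consider data $ae^{iS/\eps}$, with $a\in\calB$. At $t=0$, the unitary substitution $\Psi=e^{iS\sigma_3/2\eps}\widetilde\Psi$ replaces $L$ by
\begin{equation}\label{tL}
\tL=-i(\lam+u/2)\sigma_3+Q_a .
\end{equation}
We write $\tU$ and $\tK$ for the corresponding matrices. They have the same pointwise norms as $U$ and $K$.

The goal of this section is the following proposition about the solution $q^\eps$ of Theorem~\ref{thm:main}.

\begin{proposition}\label{prop:M}
Almost surely, for almost every $\lam\in\C^+$, we have $\Gamma(\lam)>0$ and
\begin{equation}\label{Mlimit}
\eps\log|\tr M(\lam)|\to\Gamma(\lam),\qquad \eps\log\|M(x,t;\lam)\|\to\Gamma(\lam),
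\end{equation}
the second limit being locally uniform in $(x,t)\in\R^2$.
\end{proposition}

It rests on two lemmas. The first excludes cancellations at $t=0$. It is a version of the regularization of non-self-adjoint spectra by small noise, as in the work of Hager \cite{Ha06}. The second carries an upper bound to later times.

\begin{lemma}\label{lem:initial}
Fix $\lam\in\C^+$, an interval $J=[x',x]$ with $0<|J|\le2\pi$, and a matrix $E$ with $\|E\|\le1$. For the amplitude $A^\eps$, put
\[
Z(y)=\tU(y,x')E\,\tU(x,y),\qquad \Phi=\tr\big(E\,\tU(x,x')\big).
\]
Then, almost surely, $\sup_J|Z|\le\sub(1+|\Phi|)$.
\end{lemma}

\begin{lemma}\label{lem:later}
Fix $\lam\in\C^+$ and $t\in\R$. Then, almost surely,
\[
\limsup\ \eps\log\|K(\cdot,t;\lam)\|_{L^2}\le\Gamma(\lam).
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:M}, given Lemmas~\ref{lem:initial} and~\ref{lem:later}]
If $\Gamma(\lam)=0$, then $u\equiv-2\xi$, and hence $\xi=0$. By Fubini's theorem it suffices to prove \eqref{Mlimit} almost surely for each fixed $\lam$ with $\xi\ne0$.

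Apply Lemma~\ref{lem:initial} with the four matrix units as $E$. Then $Z(y)$ is any column of $\tU(y,x')$ times any row of $\tU(x,y)$. So at $t=0$,
\[
d(x,y)+d(y,x')\le d(x,x')+o(1),\qquad x'\le y\le x .
\]
Almost surely this holds for $x'=0$ and all rational multiples $x\in(0,2\pi]$ of $2\pi$. Iterate it along a fine partition of $[0,2\pi]$, and apply Lemma~\ref{lem:wkb} on each piece. This gives $\liminf\eps\log\|M(0,0)\|\ge\Gamma$. The matching upper bound is \eqref{wkb.upper}. Lemma~\ref{lem:initial} with $E=I$ and $J=[0,2\pi]$ gives
\[
\|M(0,0)\|\le\sub(1+|\tr M|),
\]
and the first limit in \eqref{Mlimit} follows.

By this limit and Lemma~\ref{lem:later}, almost surely $\|M(\cdot,t)\|_{L^2}\le e^{(\Gamma+o(1))/\eps}$ for every rational $t$. By \eqref{equi}, the functions $\eps\log\|M(x,t)\|$ are equicontinuous. Hence $\eps\log\|M\|\le\Gamma+o(1)$ locally uniformly. The lower bound follows from $2\|M\|\ge|\tr M|$.
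\end{proof}

\subsection{The initial time}

\begin{proof}[Proof of Lemma~\ref{lem:initial}]
Since $A^\eps$ converges uniformly, it suffices to work on the events $\|A^\eps\|_\infty\le r$, for each integer $r$. Constants may depend on $r$, $\lam$, $u$ and $J$. We first bound $Z$ by derivatives of $\Phi$, and then bound those by $\Phi$.

\emph{Step 1.} From $\eps Z_y=[\tL,Z]$ we get $|Z_y|\le C|Z|/\eps$, and so
\[
\sup_J|Z|^2\le C\eps^{-1}\|Z\|_{L^2(J)}^2 .
\]
Extend $Z$ by zero to an interval of length $2\pi$. Integration by parts in its Fourier coefficients, with the last two bounds, gives
\[
\sum_{|k|>N/\eps}|\hat Z(k)|^2\le CN^{-1}\|Z\|_{L^2(J)}^2,\qquad N\ge1 .
\]
Since $\tr Z=\Phi$ and $\det Z=\det E$, the diagonal entries of $Z$ are the roots of $z^2-\Phi z+\det E+Z_{12}Z_{21}$. Hence
\[
|Z|\le C\big(1+|\Phi|+|Z_{12}|+|Z_{21}|\big).
\]
By \eqref{duhamel}, the derivative of $\Phi$ with respect to the amplitude is
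\[
D_b\Phi=\frac1\eps\int_J\big(bZ_{21}-\bar bZ_{12}\big)\,dy .
\]
Let $b$ range over the set $\mathcal E=\{e^{iky},\,ie^{iky}:|k|\le N/\eps\}$. These derivatives control the Fourier coefficients of $Z_{12}$ and $Z_{21}$ with $|k|\le N/\eps$. For $N$ large and fixed the remaining coefficients can be absorbed, and we obtain
\begin{equation}\label{Zbound}
\sup_J|Z|\le C\eps^{-1/2}\Big(1+|\Phi|+\sum_{b\in\mathcal E}|D_b\Phi|\Big).
\end{equation}

\emph{Step 2.} Fix $b\in\mathcal E$, and condition on all the Gaussian variables in \eqref{W} except the one multiplying $b$. Then $A^\eps=a+\tau b$, where the real variable $\tau$ has density at most $\sub$ by \eqref{key}, uniformly in $b$. If this line meets the set $\|\cdot\|_\infty\le r$, we may choose $a$ in that set. Only $|\tau|\le2r$ then matters.

The real and imaginary parts of $\Phi(a+\tau b)$ extend to entire functions of $\tau$, bounded by $e^{C/\eps}$ for complex $|\tau|\le4r$. Let $\phi$ be either of them, and let $n(v)$ be the number of solutions of $\phi=v$ in $[-2r,2r]$. For $|v|\le e^{C/\eps}$, Jensen's formula gives
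\[
n(v)\le\log_2\frac{2e^{C/\eps}}{|\phi(0)-v|},
\]
and $n(v)=0$ for other $v$. Therefore
\[
\int_{-2r}^{2r}\frac{|\phi'|}{1+|\phi|}\,d\tau=\int_\R\frac{n(v)}{1+|v|}\,dv\le C\eps^{-2}.
\]
It follows that
\[
\E\Big[\mathbf 1_{\{\|A^\eps\|_\infty\le r\}}\frac{|D_b\Phi|}{1+|\Phi|}\Big]\le\sub .
\]
Sum over the $O(1/\eps)$ elements of $\mathcal E$, and use \eqref{Zbound} and \eqref{BC}.
\end{proof}

\subsection{Integration by parts}

Let $\calH$ be the space defined like $\calB$, but with the weight $\langle k\rangle w(k)$. We view it as a real Hilbert space. It is the Cameron--Martin space of $W$, and its trigonometric orthonormal basis $(e_l)$ satisfies
\[
\sum_l\|e_l\|_\calB^2=2\sum_k\langle k\rangle^{-2}<\infty .
\]

We use the following standard fact \cite[Proposition 1.3.1]{Nu06}. Let $Y:\calB\to\calH$ be $C^1$, bounded, and with bounded derivative. Then there is a random variable $\delta_Y$ with
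\[
\E\,\delta_Y^2\le\E\|Y(W)\|_\calH^2+\E\sum_l\|D_{e_l}Y(W)\|_\calH^2,
\]
such that $\E[(D_Yf)(W)]=\E[f(W)\delta_Y]$ for every bounded $C^1$ function $f$ with bounded derivative. After translation and scaling, this gives
\begin{equation}\label{ibp}
\big|\E(D_Yf)(A^\eps)\big|\le\frac C{s_\eps}\,\sup_\calB\big(\|Y\|_\calH+\|DY\|_{\calB\to\calH}\big)\,\big(\E|f(A^\eps)|^2\big)^{1/2}.
\end{equation}
The right side contains no derivative of $f$. This is essential, because the derivative of the NLS flow can be exponentially large in $1/\eps$. Formulas of this kind underlie the quasi-invariance theorems of Cruzeiro \cite{Cr83}; see also Tzvetkov \cite{Tz15} for Hamiltonian equations. We will apply \eqref{ibp} to the fields $Y_c$, and not to the NLS vector field. The next lemma provides the bounds in $\calH$.

\begin{lemma}\label{lem:regular}
Fix $\lam$, and let $a$ range over a bounded subset of $\calB$. Suppose that $Z$ is a periodic $C^1$ solution of $\eps Z_x=[\tL,Z]+E$, where the matrix function $E$ has entries in $\calB$. Then
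\[
\|Z\|_\calH\le\sub\big(\|Z\|_{L^2}+\|E\|_\calB\big).
\]
Moreover, $a\mapsto\tK$ is a $C^1$ map from $\calB$ to $\calH$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the projection on the frequencies $|k|>N/\eps$, and put $\mathcal TZ=(\eps\partial_x)^{-1}\Pi[\tL,Z]$. Since $\calB$ is an algebra, we can fix $N$, independently of $\eps$, so that $\mathcal T$ has norm at most $1/2$ on both $L^2$ and $\calB$. Then
\[
Z=(1-\mathcal T)^{-1}\big((1-\Pi)Z+(\eps\partial_x)^{-1}\Pi E\big).
\]
Hence $\|Z\|_\calB\le Cw(N/\eps)\|Z\|_{L^2}+C\|E\|_\calB$. The equation now bounds $Z_x$ in $\calB$, and \eqref{key} gives the estimate. The map $a\mapsto\tK$ is $C^1$ into $L^2$. The last display with $E=0$ shows that it is $C^1$ into $\calB$, and the equation shows that it is $C^1$ into $\calH$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:later}]
Fix $\delta>0$ and $a_*\in\calB$. Write $\Gamma_a$ for the value of $\Gamma(\lam)$ with amplitude $a$, and put $\Lambda=e^{(\Gamma_{a_*}+\delta)/\eps}$. By \eqref{wkb.upper} there is $r>0$ with the following property. For $\|a-a_*\|_\calB\le2r$ and small $\eps$, we have $|\Gamma_a-\Gamma_{a_*}|\le\delta$ and
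\[
\|\tU(x+2\pi,y)\|\,\|\tU(y,x)\|\le\Lambda,\qquad x\le y\le x+2\pi .
\]
With \eqref{duhamel}, this gives $|\tK|\le C\Lambda$ and $|D_b\tK|\le C\eps^{-1}\Lambda\|b\|_\infty$. Apply Lemma~\ref{lem:regular} to $\tK$ with $E=0$, and then to $D_b\tK$ with $E=[Q_b,\tK]$. We obtain
\begin{equation}\label{KH}
\|\tK\|_\calH+\|D\tK\|_{\calB\to\calH}\le\sub\Lambda\qquad\text{for }\|a-a_*\|_\calB\le2r .
\end{equation}

Let $F_t(a)=F(q(t))$, where $q$ solves \eqref{NLS} with data $ae^{iS/\eps}$. In the variable $a$, the vector field $Y_c$ becomes
\[
\widetilde Y_c=c\tK_{12}+\overline{c\tK_{21}} .
\]
By Lemma~\ref{lem:commute} and the chain rule, the identity \eqref{identity} takes the form
\begin{equation}\label{pulled}
\eps\frac d{dt}\|K(t)\|_{L^2}^2=4i\eta^2\big(D_{\widetilde Y_1}+iD_{\widetilde Y_i}\big)F_t(a).
\end{equation}

Let $\chi:\calB\to[0,1]$ be a smooth function of $\|a-a_*\|_\calB^2$, equal to $1$ for $\|a-a_*\|_\calB\le r$ and to $0$ for $\|a-a_*\|_\calB\ge2r$. Put
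\[
I(t)=\E\big[\chi(A^\eps)^2\|K(t)\|_{L^2}^2\big].
\]
For fixed $\eps$, the function $F_t$ and its derivative are bounded on the support of $\chi$, locally uniformly in $t$. So we may differentiate under the expectation and use \eqref{ibp}. For $Y=\widetilde Y_1$ or $\widetilde Y_i$, write
\[
\chi^2D_YF_t=D_{\chi Y}(\chi F_t)-\chi F_t\,D_Y\chi .
\]
We estimate the first term by \eqref{ibp}, \eqref{KH} and \eqref{key}, and the second by \eqref{KH}. The result is
\[
\big|\E[\chi^2D_YF_t]\big|\le\sub\Lambda\,\big(\E|\chi F_t|^2\big)^{1/2}.
\]
Conservation of mass gives $|F_t|\le C\|K(t)\|_{L^2}$ on the support of $\chi$. Hence \eqref{pulled} implies
\[
|I'(t)|\le\sub\Lambda\,I(t)^{1/2},
\]
uniformly in $t$. Since $I(0)\le C\Lambda^2$, we conclude that
\[
I(t)^{1/2}\le\sub(1+|t|)\Lambda .
\]

On the event $\|A-a_*\|_\calB<r$ we have $\chi(A^\eps)=1$ for small $\eps$. By \eqref{BC}, almost surely on this event,
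\[
\limsup\ \eps\log\|K(t)\|_{L^2}\le\Gamma_{a_*}+\delta\le\Gamma_A+2\delta .
\]
Countably many of these open balls cover the separable space $\calB$. Letting $\delta\to0$ along a sequence completes the proof.
\end{proof}

\section{Uniqueness and compactness for the limiting problem}\label{sec:problem}

In this section $A$ and $u$ are continuous and $\int_\T u=0$. The function $\gamma$ is jointly continuous. In $\C^+$, the function $\gamma(x;\cdot)$ vanishes exactly on the segment $\{-u(x)/2+i\eta:0<\eta\le|A(x)|\}$, and it is harmonic elsewhere. Let $\Sigma$ be the union of these segments. It is closed in $\C^+$ and lies in $|\lam|<r_0$.

Let $\Omega=\{\lam\in\C^+:\Gamma(\lam)>0\}$. If $u\not\equiv0$, then $\Omega=\C^+$. If $u\equiv0$, then $\Omega=\C^+\setminus(0,i\eta_0]$, where $\eta_0=\min|A|$. Since $G(y+2\pi)=G(y)+\Gamma$, we have $G(y)\to\pm\infty$ as $y\to\pm\infty$, locally uniformly in $\Omega$.

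\subsection{Comparison with the initial data}

\begin{lemma}\label{lem:cont}
Every solution $g$ of Problem~\ref{prob} is continuous in $\Omega$ and harmonic in $\C^+\setminus\Sigma$. For $|\lam|\ge r_0$,
\begin{equation}\label{laurent}
g(\lam)=\imag\Big(\theta+\sum_{k\ge1}c_k\lam^{-k}\Big),\qquad c_k\in\R .
\end{equation}
\end{lemma}

\begin{proof}
On a disk with closure in $\Omega$, choose $y_-<y_+$ with $G(y_-)<g<G(y_+)$. By (i), both $g-G(y_-)$ and $G(y_+)-g$ have subharmonic representatives there. Their sum equals the continuous function $G(y_+)-G(y_-)$ almost everywhere, and hence everywhere. Both are upper semicontinuous, so both are continuous. Off $\Sigma$ the sum is harmonic, so both are harmonic. By (ii), $g-\imag\theta$ extends by odd reflection to a bounded harmonic function near $\{|\lam|\ge r_0\}$. This gives \eqref{laurent}.
\end{proof}

The next proof compares two solutions through the family $G(y)$, much as Kruzhkov \cite{Kr70} compares entropy solutions through constants.

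\begin{proposition}\label{prop:unique}
If $u\not\equiv0$, then Problem~\ref{prob} has at most one solution.
\end{proposition}

\begin{proof}
Let $g_1$ and $g_2$ be solutions, and suppose that $g_1(\lam_0)>g_2(\lam_0)$. Choose $y$ with $g_1(\lam_0)>G(y;\lam_0)>g_2(\lam_0)$. Near $\lam_0$,
\[
g_1-g_2=|g_1-G(y)|+|g_2-G(y)|
\]
is subharmonic. So the continuous function $(g_1-g_2)^+$ is subharmonic in $\C^+$. By (ii) it is bounded and tends to zero at $\R$. It therefore vanishes, by the Phragm\'en--Lindel\"of principle.
\end{proof}

\subsection{Constant phase}

\begin{proposition}\label{prop:frozen}
If $u\equiv0$, then every solution of Problem~\ref{prob} satisfies
\[
g(\lam)+g(-\bar\lam)=2G(x;\lam),\qquad\lam\in\Omega .
\]
In particular, $2c_1=\int_0^x|A|^2$.
\end{proposition}

\begin{proof}
Here $\Sigma$ lies on the imaginary axis, and $G(y;-\bar\lam)=G(y;\lam)$. Put $h=g-G(x)$ and $v(\lam)=h(\lam)+h(-\bar\lam)$. The function $\imag\lam^2$ is odd under $\lam\mapsto-\bar\lam$. So (ii) and \eqref{gamma} give $|v|\le C\min(1,\eta)$.

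We claim that $|v|$ is subharmonic in $\Omega$. Off the imaginary axis, $v$ is harmonic. At a point of the axis in $\Omega$ where $v>0$, we have $h>0$. So $h$ is subharmonic nearby, and so is $v$. The case $v<0$ is the same, and the claim follows.

It remains to show that $v$ tends to zero at the open slit $(0,i\eta_0)$, when $\eta_0>0$. In the half-disk $|\lam|<\eta_0$, the function $\Gamma$ is the absolute value of the harmonic function $\int_\T\imag\sqrt{\lam^2+|A|^2}\,dx$, taken with the principal branch. Thus $\Gamma^2$ is smooth there, and
\[
\Gamma(\xi+i\eta)=c(\eta)|\xi|+O(\xi^2),\qquad c(\eta)=\int_\T\frac{\eta\,dx}{\sqrt{|A|^2-\eta^2}}>0 .
\]
By (i) with $y=x-2\pi k$, the function $(h+k\Gamma)^2$ is subharmonic for every $k\in\Z$. Hence $\Delta(h^2)$ and $\Delta(h\Gamma)$ are Radon measures in the half-disk, and their restrictions to the slit satisfy
\[
\Delta(h^2)+2k\,\Delta(h\Gamma)\ge0\qquad\text{for all }k\in\Z .
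\]
So the restriction of $\Delta(h\Gamma)$ to the slit is zero.

By Fatou's theorem, $h$ has boundary values $h_\pm(\eta)$ from the two sides at almost every point of the slit. Test $\Delta(h\Gamma)$ against $\varphi(\eta)\vartheta(\xi/r)$, where $\varphi\in C_0^\infty(0,\eta_0)$, $\vartheta\in C_0^\infty(\R)$ and $\vartheta(0)=1$. The integral of $|s|\vartheta''(s)$ over each half-line equals $1$. Letting $r\to0$, we obtain
\[
0=\int\varphi(\eta)\,c(\eta)\big(h_+(\eta)+h_-(\eta)\big)\,d\eta .
\]
Thus $v$ has boundary values zero almost everywhere on the slit. Being bounded and harmonic in each quadrant, it tends to zero at every point of the open slit.

The bounded subharmonic function $|v|$ now tends to zero at every boundary point of $\Omega$, except possibly $i\eta_0$ and $\infty$. Hence $v=0$. The value of $c_1$ follows by expanding \eqref{gamma} along the imaginary axis.
\end{proof}

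In both cases, then, $m(x,t):=2c_1$ does not depend on the choice of solution.

\subsection{Compactness}

\begin{lemma}\label{lem:compact}
Fix $x$ and $t$. Let $g_n$ be real functions on $\C^+$. For each $y\in\R$, let $d_n(y;\cdot)$ be a locally uniformly bounded sequence of subharmonic functions. Suppose that, for each $y$ and almost every $\lam$,
\[
d_n(y;\lam)-|g_n(\lam)-G(y;\lam)|\to0,\qquad \limsup|g_n-\imag\theta|\le\frac{C\eta}{1+|\lam|}.
\]
Then a subsequence of $g_n$ converges almost everywhere to a solution of Problem~\ref{prob}, with the same constant $C$.
\end{lemma}

\begin{proof}
A locally uniformly bounded family of subharmonic functions is precompact in $L^1_{\mathrm{loc}}$. So, along a subsequence, $d_n(0)$ and $d_n(2\pi)$ converge almost everywhere. The same is then true of $|g_n|$ and $|g_n-\Gamma|$. Since $2\Gamma g_n=g_n^2-(g_n-\Gamma)^2+\Gamma^2$ and $\Gamma>0$ almost everywhere, $g_n$ converges almost everywhere to some $g$. For each $y$, dominated convergence gives $d_n(y)\to|g-G(y)|$ in $L^1_{\mathrm{loc}}$. This proves (i), and (ii) is immediate.
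\end{proof}

\section{Semiclassical asymptotics for solutions of NLS}\label{sec:limit}

Fix a realization of $W\in\calB$ for which Proposition~\ref{prop:M} holds. The rest of the argument is deterministic.

\subsection{Convergence of the Floquet solutions}

Let $\lam$ satisfy the conclusion of Proposition~\ref{prop:M}. For small $\eps$, the matrix $M(0,0)$ has eigenvalues $\mu^{\pm1}$, with $\eps\log|\mu|\to\Gamma>0$. Let $\Psi_\pm$ be the solutions of \eqref{lax} whose values at $(0,0)$ are corresponding unit eigenvectors. Then $\Psi_\pm(x+2\pi,t)=\mu^{\pm1}\Psi_\pm(x,t)$. Define
\[
g^\eps(P;\lam)=\eps\log|\Psi_+(P;\lam)| .
\]

\begin{lemma}\label{lem:floquet}
For almost every $\lam\in\C^+$:
\begin{itemize}
\item[(i)] $d(P,P')-|g^\eps(P)-g^\eps(P')|\to0$, locally uniformly in $P$ and $P'$;
\item[(ii)] $g^\eps(y,0)\to G(y)$ for every $y\in\R$;
\item[(iii)] $|g^\eps(x,t)-\imag\theta|\le C\eta/(1+|\lam|)+o(1)$, locally uniformly in $(x,t)$. The constant $C$ depends only on upper bounds for $r_0$, $|x|$ and $|t|$.
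\end{itemize}
\end{lemma}

\begin{proof}
(i) The spectral projection $(M(P)-\mu^{-1})/(\mu-\mu^{-1})$ has norm
\[
\kappa(P)=\frac{|\Psi_+(P)|\,|\Psi_-(P)|}{|\det(\Psi_+,\Psi_-)|},
\]
where the determinant is constant. By \eqref{Mlimit}, $\kappa\le\sub$ locally uniformly. Let $B(P)$ be the matrix with columns $\Psi_\pm/|\Psi_\pm|$, so that $\|B\|\le\sqrt2$ and $\|B^{-1}\|\le\sqrt2\,\kappa$. With $h=g^\eps(P)-g^\eps(P')$,
\[
U(P,P')=B(P)\begin{pmatrix}e^{h/\eps}&0\\0&e^{-h/\eps}\kappa(P)/\kappa(P')\end{pmatrix}B(P')^{-1}.
\]
Hence $\|U\|\le2\max(\kappa(P),\kappa(P'))\,e^{|h|/\eps}$. Applying $U$ and $U^{-1}$ to $\Psi_+$ gives $\|U\|\ge e^{|h|/\eps}$.

(ii) For $0\le y\le2\pi$, the bound \eqref{wkb.upper} gives
\[
g^\eps(y,0)\le G(y)+o(1),\qquad \eps\log|\mu|-g^\eps(y,0)\le\Gamma-G(y)+o(1).
\]
Together these prove (ii) on $[0,2\pi]$. The Floquet relation extends it to all $y$.

(iii) Write $\Psi_+/|\Psi_+|=(n_1,n_2)^T$, and put $e=g^\eps-\imag\theta$. By \eqref{herm},
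\begin{equation}\label{e}
e_x=-2\eta|n_2|^2,\qquad |e_t|\le4|\xi|\eta|n_2|^2+2\eta|q||n_2| .
\end{equation}
Integrating the first relation over a period shows that $\nu=\int_\T|n_2|^2dx$ does not depend on $t$, and that
\[
\nu=\frac{2\pi\eta-\eps\log|\mu|}{2\eta}\ \longrightarrow\ \frac{2\pi\eta-\Gamma}{2\eta}\le\frac C{(1+|\lam|)^2}.
\]
The last inequality is trivial for $|\lam|\le2r_0$. For larger $\lam$ it holds because $\gamma-\eta$ is the imaginary part of a power series in $1/\lam$ with real coefficients. Now $e(0,0)=0$. Integrate \eqref{e} along the path $(0,0)\to(y,0)\to(y,t)\to(x,t)$, and average over $y\in[0,2\pi]$. This gives
\[
|e(x,t)|\le C\eta\Big((1+|x|)\nu+|t||\xi|\nu+|t|\,\|q\|_{L^2}\,\nu^{1/2}\Big),
\]
and (iii) follows.
\end{proof}

\subsection{Convergence of the densities}

\begin{proposition}\label{prop:mass}
For the pair $(A,u)$, Problem~\ref{prob} has a solution for all $x$ and $t$, with a constant $C$ as in Lemma~\ref{lem:floquet}(iii). If $t_n\to t$ and $x'<x<x'+2\pi$, then
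\begin{equation}\label{mass}
\int_{x'}^x|q^{\eps_n}(y,t_n)|^2\,dy\ \longrightarrow\ m(x,t)-m(x',t),
\end{equation}
and the right side is at most $4r_0^2(x-x')$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:floquet} and \eqref{equi}, Lemma~\ref{lem:compact} applies to
\[
g_n=g^{\eps_n}(x,t_n),\qquad d_n(y)=d\big((x,t_n),(y,0)\big).
\]
So every subsequence has a further subsequence along which $g^{\eps_n}(x,t_n)$ and $g^{\eps_n}(x',t_n)$ converge almost everywhere. The limits $g_1$ and $g_0$ solve Problem~\ref{prob} at $(x,t)$ and $(x',t)$. It suffices to prove \eqref{mass} along such a subsequence.

Put $J=[x',x]$ and $m_J=m(x,t)-m(x',t)$. For large $\eta$, condition (ii) of Problem~\ref{prob} gives $g_1>g_0$ on the whole line $\imag\lam=\eta$. Choose such a line, with $\eta>r_0$, on which the limits above and in Lemma~\ref{lem:floquet}(i) hold almost everywhere. Lemma~\ref{lem:plancherel} and Fatou's lemma give
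\[
\int_\R\big(|J|\eta-g_1+g_0\big)(\xi+i\eta)\,d\xi\le\frac\pi2\liminf\int_J|q^{\eps_n}(y,t_n)|^2dy .
\]
By \eqref{laurent} the left side equals $\frac\pi2m_J$, because $\int_\R\imag(1/\lam)\,d\xi=-\pi$ and the higher powers integrate to zero.

The same argument applies to $[x,x'+2\pi]$, with $g_0+\Gamma$ as the limit at the right endpoint. It shows that the lower limit of the mass in that interval is at least $\int_\T|A|^2-m_J$. The two masses add up to $\int_\T|A^{\eps_n}|^2$, which tends to $\int_\T|A|^2$. This proves \eqref{mass}.

Finally, \eqref{e} gives $0\le|J|\eta-g_1+g_0\le2|J|\eta$. In the part of $\C^+$ where $|\lam|\ge r_0$, this function is bounded and harmonic. By the maximum principle it is at most $2|J|r_0^2\eta/|\lam|^2$ there. Hence $m_J\le4r_0^2|J|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:problem}]
The expansion \eqref{expansion} and part (i) follow from Lemma~\ref{lem:cont} and Propositions~\ref{prop:unique} and~\ref{prop:frozen}. If $A,u\in\calB$, apply Proposition~\ref{prop:mass} with $A_0=A$ and $s_\eps=\eps$. This gives existence and part (iii).

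Now suppose that $(|A_n|,u_n)\to(|A|,u)$ uniformly, and that Problem~\ref{prob} for $(A_n,u_n)$ has solutions $g_n$ with a common constant $C$. The corresponding functions $G_n(y)$ converge locally uniformly to $G(y)$. Apply Lemma~\ref{lem:compact} with $d_n(y)=|g_n-G_n(y)|$. Every subsequence of $g_n$ then has a further subsequence converging to a solution for $(A,u)$, with the same $C$. The coefficients in \eqref{laurent} converge as well, by dominated convergence.

Taking trigonometric polynomials for $(A_n,u_n)$ gives existence and part (iii) for all continuous data, with $C$ controlled by $r_0$, $|x|$ and $|t|$. Taking an arbitrary convergent sequence then gives part (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The limit \eqref{mass} holds for every convergent sequence $t_n$. So, for each $x\in[0,2\pi]$, the integral $\int_0^x|q^{\eps_n}|^2dy$ converges to $\int_0^x\rho\,dy$ locally uniformly in $t$. The integrals are monotone in $x$ and $\rho$ is bounded, so the convergence is uniform in $x$ too. This is \eqref{limit}.

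Every test function on $\T\times\R$ has the form $\varphi_0(t)+\partial_x\varphi_1(x,t)$, with test functions $\varphi_0$ and $\varphi_1$. From $\rho^\eps_t+j^\eps_x=0$ and conservation of momentum,
\[
\iint j^\eps(\varphi_0+\partial_x\varphi_1)\,dx\,dt=\Big(\int_\T|A^\eps|^2u\,dx+O(\eps)\Big)\int\varphi_0\,dt-\iint\rho^\eps\,\partial_t\varphi_1\,dx\,dt .
\]
The assertion about $j^\eps$ now follows from \eqref{limit}.
\end{proof}

\appendix

\section{A Plancherel inequality}\label{app:plancherel}

The following form of the classical trace formula plays the role of the weak Plancherel formula in \cite[Appendix A]{JLPS18}.

\begin{lemma}\label{lem:plancherel}
Let $q$ be continuous on $J=[x',x]$. For every $\eta>0$,
\[
\int_\R\big(|J|\eta-d(x,x';\xi+i\eta)\big)\,d\xi\le\frac\pi2\int_J|q|^2\,dy,
\]
and the integrand on the left is nonnegative.
\end{lemma}

\begin{proof}
By \eqref{herm}, $d(x,x')\le|J|\eta$. Let $(f_1,f_2)^T$ be the first column of $e^{i\lam(y-x')/\eps}U(y,x')$. Then $|f_1|\le1$ in $\C^+$, and
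\[
\eps f_1'=qf_2,\qquad f_2(y)=-\frac1\eps\int_{x'}^ye^{2i\lam(y-s)/\eps}\,\bar q(s)f_1(s)\,ds .
\]
Take $\lam=i\eta$ and let $\eta\to\infty$. Then $f_2=O(1/\eta)$, so $f_1\to1$ uniformly, and $2\eta f_2\to-\bar q$ boundedly on $(x',x]$. Thus $\alpha(\lam)=f_1(x;\lam)$ satisfies
\begin{equation}\label{alpha}
-\eta\log|\alpha(i\eta)|\to\frac1{2\eps}\int_J|q|^2\,dy .
\end{equation}
The function $\alpha$ is analytic and bounded by one in $\C^+$. If $\lam_k$ are its zeros, the canonical factorization reads
\[
-\log|\alpha(\lam)|=c\eta+\sum_k\log\Big|\frac{\lam-\bar\lam_k}{\lam-\lam_k}\Big|+\int_\R\frac{\eta\,d\sigma(s)}{|\lam-s|^2},
\]
with $c\ge0$ and a measure $\sigma\ge0$. By \eqref{alpha} and Fatou's lemma, $c=0$ and
\[
2\sum_k\imag\lam_k+\sigma(\R)\le\frac1{2\eps}\int_J|q|^2\,dy .
\]
Integrating in $\xi$ gives
\[
-\int_\R\log|\alpha(\xi+i\eta)|\,d\xi=2\pi\sum_k\min(\eta,\imag\lam_k)+\pi\sigma(\R)\le\frac\pi{2\eps}\int_J|q|^2\,dy .
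\]
The lemma follows, since $|J|\eta-d(x,x')\le-\eps\log|\alpha|$.
\end{proof}

\section{Transfer matrices for slowly varying coefficients}\label{app:wkb}

\begin{lemma}\label{lem:wkb}
Fix $\lam\in\C^+$, continuous functions $a_*$ and $u$ on $\T$, and $\delta>0$. Let $\gamma_*$ be given by \eqref{gamma} with amplitude $a_*$. There are $r,\ell,C>0$ such that, if $\|a-a_*\|_\infty\le r$, the transfer matrix of \eqref{tL} satisfies
\[
\Big|\eps\log\|\tU(x,x')\|-\int_{x'}^x\gamma_*\,dy\Big|\le\delta(x-x')+C\eps,\qquad 0\le x-x'\le\ell .
\]
Consequently, with a larger $C$,
\begin{equation}\label{wkb.upper}
\eps\log\|\tU(x,x')\|\le\int_{x'}^x\gamma_*\,dy+2\pi\delta+C\eps,\qquad 0\le x-x'\le2\pi .
\end{equation}
\end{lemma}

\begin{proof}
Fix $x_0$. For $a=a_*$, the matrix $\tL(x_0)$ has eigenvalues $\pm\zeta$, with $\real\zeta=\gamma_0:=\gamma_*(x_0)$. Triangularize it and rescale the basis, so that it lies within $\delta/4$ of $\zeta\sigma_3$. For $x$ near $x_0$ and $a$ near $a_*$, the matrix $\tL(x)$ then lies within $\delta/2$ of $\zeta\sigma_3$ in this basis, and $|\gamma_*(x)-\gamma_0|\le\delta/2$. In these coordinates a solution $v$ satisfies
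\[
\eps\partial_x|v|^2\le(2\gamma_0+\delta)|v|^2,\qquad
\eps\partial_x\big(|v_1|^2-|v_2|^2\big)\ge(2\gamma_0-\delta)|v|^2 .
\]
The first inequality gives the upper bound. If $2\gamma_0\ge\delta$, the second gives the lower bound when applied to the solution with $v(x')=(1,0)^T$. If $2\gamma_0<\delta$, the lower bound follows from $\|\tU\|\ge1$. The change of basis accounts for the term $C\eps$.

Cover $\T$ by finitely many such neighborhoods, and let $\ell$ be a Lebesgue number of the cover. Then \eqref{wkb.upper} follows by subdividing $[x',x]$.
\end{proof}

\end{document}
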